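\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tp}{type}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\sym}{\mathrm{sym}}
\title{Transcendence and undecidability of graph inducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The inducibility of a graph \(H\) is the largest limiting density of induced
copies of \(H\) in large graphs. We prove that the optimum of any rational
polynomial in the subgraph densities of a multipartite graph is, up to a
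computable rational affine map, the inducibility of a single graph.
Consequently some graph has transcendental inducibility, every real number
field is generated by an inducibility, and no algorithm decides whether the
inducibility of a given graph equals a given rational number. We also obtain a
graph whose inducibility is attained at every edge density in an interval,
answering a question of Liu, Mubayi and Reiher.
\end{abstract}

\section{Introduction}\label{sec:intro}

For graphs \(H\) and \(G\), let \(p(H,G)\) be the proportion of the
\(|V(H)|\)-subsets of \(V(G)\) that induce a copy of \(H\). The
\emph{inducibility} of \(H\) is
\[
  \ind(H)=\lim_{N\to\infty}\ \max_{|V(G)|=N}p(H,G).
\]
It was introduced in 1975 by Pippenger and Golumbic~\cite{PG}, who showed that
the limit exists and can be computed to any prescribed accuracy. For
\(x\in[0,1]\), let \(I(H,x)\) be the largest limit of \(p(H,G)\) along growing
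sequences of graphs whose edge density tends to \(x\). Thus
\(\ind(H)=\max_xI(H,x)\).

Exact values are hard to find, and the inducibility of the four-vertex path is
a well-known open case~\cite{EL}. Brown and Sidorenko~\cite{BS} reduced the
problem for complete bipartite graphs to maximizing a polynomial in one
variable, and Liu, Ma and Zhu~\cite{LMZ} treated Tur\'an graphs. Flag algebras
have settled many small graphs~\cite{Hirst,BHLP,Six}. Yuster~\cite{Yuster} and
Fox, Huang and Lee~\cite{FHL} studied typical graphs. Hatami, Hirst and
Norine~\cite{HHN} proved that the inducibility of a large balanced blow-up of
a graph is attained by blow-ups of that graph; see Chen and Liu~\cite{CL} for
an exact version. As far as we know, every inducibility determined so far is
algebraic, and it has been open whether this is always so and whether an
algorithm can compare an inducibility exactly with a rational number.

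More is known when several densities may be combined. Hatami and
Norine~\cite{HN} proved that linear inequalities between subgraph densities
are undecidable, and Blekherman, Raymond and Wei~\cite{BRW} did the same for
weighted homomorphism densities. These reductions use many graphs, with
coefficients of both signs. Liu, Mubayi and Reiher~\cite{LMR} observed that the
analogue of \(I(H,x)\) for a sum of two graphs can have two global maxima. They
asked whether this can happen for a single graph, and whether \(I(H,x)\) can
equal \(\ind(H)\) on a whole interval. Balogh, Lidick\'y and Luo~\cite{BLL}
answered a related question by finding local maxima that are not global.

For hypergraph Tur\'an densities, the corresponding arithmetic and algorithmic
questions were answered recently. Finite forbidden families give densities of
unbounded algebraic degree~\cite{LP}, and Li, Liu and Liu~\cite{LLL} obtained
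transcendental values and undecidability. Li and Liu~\cite{LL} proved
undecidability for a single forbidden \(3\)-graph. Xiao and Yang~\cite{XY}
showed that every real number field is generated by the Tur\'an density of a
single hypergraph. We settle these questions for the inducibility of a single
graph, together with the two questions of Liu, Mubayi and Reiher.

\begin{theorem}\label{thm:main}
The following statements hold.
\begin{enumerate}
\item[(a)] For every real algebraic number \(\alpha\) there are a graph \(H\)
and rationals \(a>0\) and \(b\) with \(\ind(H)=a\alpha+b\). Hence every number
field \(K\subset\R\) equals \(\Q(\ind(H))\) for some \(H\).
\item[(b)] There are a graph \(H\) and rationals \(a>0\) and \(b\) with
\(\ind(H)=a\log2+b\). In particular, \(\ind(H)\) is transcendental.
\item[(c)] No algorithm decides, given a graph \(H\) and a rational \(c\),
whether \(\ind(H)=c\). The same holds for the inequality \(\ind(H)\le c\).
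\item[(d)] There is a graph \(H\) such that \(I(H,x)=\ind(H)\) for all \(x\) in
an interval of positive length.
\end{enumerate}
\end{theorem}

All four parts come from one conversion theorem. For a finite set \(L\), an
\emph{\(L\)-graph} is a finite graph whose vertices carry labels from \(L\). It
is \emph{proper} if adjacent vertices have different labels. An \emph{induced
map} \(\varphi:F\to G\) is a label-preserving map, not necessarily injective,
such that \(uv\in E(F)\) if and only if \(\varphi(u)\varphi(v)\in E(G)\). A
\emph{weighted} graph \(G\) has vertex weights \(x_u\ge0\), whose sum is its
\emph{mass}. Put
\[
  t(F,G)=\sum_{\varphi:F\to G\text{ induced}}\ \prod_{v\in V(F)}x_{\varphi(v)},
\]
and extend \(t(\cdot,G)\) linearly. For a finite rational linear combination
\(f\) of \(L\)-graphs, let \(\mu(f)\) be the supremum of \(t(f,G)\) over all
proper weighted \(L\)-graphs of mass one.

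\begin{theorem}\label{thm:conversion}
From \(L\) and \(f\) one can compute an unlabelled graph \(H\) and rationals
\(a>0\) and \(b\) such that \(\ind(H)=a\mu(f)+b\).
\end{theorem}

The strategy comes from Xiao and Yang~\cite{XY}. They first realize a number
with a finite list of hypergraphs. They then build one hypergraph that carries
the whole list, and add so many symmetric classes, called pads, that the
optimum becomes rigid and changes only by an explicit rational transformation.
We also borrow their use of a transitive symmetry to cancel first variations.
Their single hypergraph is a categorical product, which relies on the
monotonicity of Tur\'an density under homomorphisms. Induced densities have no
such monotonicity. We instead take a disjoint union of all members of the list.
In an extremal host, one member is placed in a part that is free to optimize
\(f\), and the pads absorb the others at a known rational cost.

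Section~\ref{sec:prelim} collects some inequalities for weighted graphs and an
extension theorem of Hodkinson and Otto. In Section~\ref{sec:orbit}, we
construct the pads and replace \(f\) by the orbit of one labelled graph under a
group of label permutations. In Section~\ref{sec:frame}, we encode the labels
and the group in a large blow-up and prove Theorem~\ref{thm:conversion}. In
Section~\ref{sec:values}, we construct the multipartite problems that give
Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

In a weighted graph, \(x(S)\) denotes the mass of a set \(S\). The weight of a
map, or of an ordered pair, is the product of the weights of its values. We
allow pairs \((u,u)\) and regard them as nonadjacent. Random vertices are always
chosen with probability proportional to weight. We write \(yG\) for \(G\) with
its weights multiplied by \(y\), and \(F(m)\) for the blow-up of \(F\) in which
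each vertex has \(m\) pairwise nonadjacent clones with its label. If \(\rho\) is
an injection between label sets, \(F^\rho\) is \(F\) with its labels renamed by
\(\rho\). The disjoint union \(\sqcup\) is extended bilinearly. An unlabelled
graph is treated as having just one label.

If \(G\) has mass one, then \(t(F,G)\) is the probability that independent
random vertices indexed by \(V(F)\) span \(F\). Hence the expectation of any
rational-valued function of the labelled graph spanned by a fixed number of
samples equals \(t(f,G)\) for a rational combination \(f\). By using disjoint
sets of samples, the same is true of any rational polynomial in such
expectations.

A \emph{form} of order \(k\ge1\) on \(L\) is a nonzero combination of
\(k\)-vertex \(L\)-graphs with nonnegative rational coefficients. For a form
\(f\), let \(\Lambda(f)\) be the supremum of \(t(f,G)\) over \emph{all} weighted
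\(L\)-graphs of mass one. A weighted graph of mass one attaining it is a
\emph{maximizer}.

\begin{lemma}\label{lem:ind}
If \(H\) is an unlabelled graph on \(n\) vertices, then
\(\ind(H)=n!\,\Lambda(H)/|\Aut(H)|\).
\end{lemma}
\begin{proof}
If \(G\) has \(N\) vertices of weight \(1/N\), the noninjective maps have total
weight \(O_H(1/N)\). Thus \(p(H,G)=n!\,t(H,G)/|\Aut(H)|+O_H(1/N)\). Conversely,
splitting a vertex into nonadjacent clones that share its weight does not
change \(t(H,G)\). So the value of any weighted graph is approached by its
large blow-ups with uniform weights.
\end{proof}

We shall twice need to recognize a blow-up from the density of a doubled graph.

\begin{lemma}[Doubled graphs]\label{lem:double}
Let \(J\) be a graph on \(N\) vertices, and let \(X_v\), \(v\in V(J)\), be
disjoint sets in a weighted graph \(G\) of mass one. Write
\((1-\delta)N^{-2N}\) for the total weight of the induced maps \(J(2)\to G\)
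that send both clones of each \(v\) into \(X_v\). Then \(\delta\ge0\). If
\(\delta\le1/2\), then
\[
  1-\sum_vx(X_v)\le\delta,\qquad \sum_v\bigl(Nx(X_v)-1\bigr)^2\le2N^2\delta,
\]
and the pairs in the sets \(X_v\times X_w\), including \(v=w\), whose adjacency
differs from that of \(v,w\) in \(J\) have total weight at most \(\delta\).
\end{lemma}
\begin{proof}
Put \(u_v=Nx(X_v)\). We may assume that all \(u_v>0\), since otherwise
\(\delta=1\). Then \(1-\delta=p\prod_vu_v^2\), where \(p\) is the probability
that two independent samples from each \(X_v\) give an induced map. By AM--GM
the product is at most one. So \(\delta\ge0\), and both \(p\) and the product
are at least \(1-\delta\). The bound on \(p\) shows that at most a proportion
\(\delta\) of each \(X_v\times X_w\) has the wrong adjacency. The bound on the
product gives \(\sum_v\log u_v\ge-\delta\) when \(\delta\le1/2\). Since
\(\log u\le u-1-(u-1)^2/(2N^2)\) for \(0<u\le N\), we obtain
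\[
  \Bigl(N-\sum_vu_v\Bigr)+\frac1{2N^2}\sum_v(u_v-1)^2\le\delta,
\]
and both terms on the left are nonnegative.
\end{proof}

The next inequality explains why a large number of pads is useful.

\begin{lemma}[Omitting one factor]\label{lem:omit}
Let \(d\ge1\) and \(M\ge(d+1)3^d\) be integers. If \(z_1,\dots,z_M\ge0\) have
sum at most \(M\), then \(\prod_{j\ne i}z_j^d<3^d\) for every \(i\), and
\(\sum_i\prod_{j\ne i}z_j^d\le M\).
\end{lemma}
\begin{proof}
By AM--GM, \(\prod_{j\ne i}z_j\le(M/(M-1))^{M-1}<3\). Let \(z\) maximize
\(\Phi=\sum_i\prod_{j\ne i}z_j^d\) subject to \(\sum z_i=M\). Then
\(\Phi\ge M>3^d\), so at least two summands are nonzero and all \(z_i\) are
positive. Let \(\pi_i\Phi\) be the \(i\)th summand, so that \(\pi_i<1/(d+1)\).
We have \(z_i\partial_i\Phi=d(1-\pi_i)\Phi\), and the partial derivatives are
equal at the maximum. Thus \(z_i\) is proportional to \(1-\pi_i\). As
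\(\pi_iz_i^d\) does not depend on \(i\), neither does \(\pi_i(1-\pi_i)^d\).
This function is strictly increasing on \([0,1/(d+1)]\). Hence the \(\pi_i\)
are equal, and all \(z_i=1\).
\end{proof}

A label class of the host might contain copies of the whole graph \(H\) that we
construct, as happens in iterated blow-ups. To exclude this we keep a linear
penalty on edges inside label classes. Call an edge \emph{inner} if its ends
have the same label, and let \(\iota(G)\) be the total weight of the ordered
pairs forming inner edges. For \(0<\eta\le1\), a form \(f\) is
\emph{\(\eta\)-firm} if
\[
  t(f,G)\le\Lambda(f)\bigl(1-\eta\,\iota(G)\bigr)
\]
for every weighted \(L\)-graph \(G\) of mass one. Suppose that label \(\ell\)
has mass \(y_\ell\le1\) and contributes \(\iota_\ell\) to \(\iota(G)\). Its
nonadjacent ordered pairs then have total weight \(\tilde y_\ell^{\,2}\), where
\begin{equation}\label{eq:tilde}
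  \tilde y_\ell=(y_\ell^2-\iota_\ell)^{1/2}\le y_\ell-\iota_\ell/2 .
\end{equation}

\begin{lemma}[Adjoining forms]\label{lem:adjoin}
Let \(f_1,\dots,f_s\) be forms of order \(k\) on \(L\) whose sum \(f\) is
\(\eta\)-firm. Let \(g_1,\dots,g_s\) be \(\eta\)-firm forms of order \(k'\) on a
label set disjoint from \(L\), with a common maximizer \(G_0\) and a common value
\(\Lambda(g_j)=\lambda\). Put \(y=k/(k+k')\) and \(\kappa=y^k(1-y)^{k'}\). Then
\(h=\sum_jf_j\sqcup g_j\) is \(\eta\)-firm and
\(\Lambda(h)=\kappa\lambda\Lambda(f)\). Moreover,
\(t(h,yG\sqcup(1-y)G_0)=\kappa\lambda\,t(f,G)\) for every weighted \(L\)-graph
\(G\).
\end{lemma}
\begin{proof}
The last identity follows from the definitions and gives
\(\Lambda(h)\ge\kappa\lambda\Lambda(f)\). Now let \(G\) be a host of mass one on
both label sets. We may assume that its two parts are \(zG_1\) and
\((1-z)G_2\), where \(0<z<1\) and \(G_1,G_2\) have mass one. Ignoring the
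adjacencies between the parts gives
\[
  t(h,G)\le z^k(1-z)^{k'}\sum_jt(f_j,G_1)t(g_j,G_2)
  \le\kappa\lambda\Lambda(f)\bigl(1-\eta\iota(G_1)\bigr)\bigl(1-\eta\iota(G_2)\bigr).
\]
It remains to note that \(\iota(G)\le\max\{\iota(G_1),\iota(G_2)\}\).
\end{proof}

Finally we state the clique-faithful extension theorem for one relation.

\begin{theorem}[Hodkinson and Otto {\cite[Theorem~9]{HO}}]\label{thm:HO}
Let \(A\) be a finite set and \(R\subseteq A^k\). There are a finite set
\(A^*\supseteq A\) and a relation \(R^*\subseteq(A^*)^k\) with
\(R^*\cap A^k=R\) that have the following properties.
\begin{enumerate}
\item[(i)] Every isomorphism between induced substructures of \((A,R)\) extends
to an automorphism of \((A^*,R^*)\).
\item[(ii)] If every two distinct elements of \(S\subseteq A^*\) occur together
in a tuple of \(R^*\), then some automorphism of \((A^*,R^*)\) maps \(S\) into
\(A\).
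\end{enumerate}
\end{theorem}
Both properties can be checked in finite time, so such an extension can be
found by exhaustive search.

\section{Orbits of labelled graphs}\label{sec:orbit}

We first replace an arbitrary combination by a sum of relabellings of one
graph.

\begin{theorem}\label{thm:orbit}
From a rational combination \(f\) of \(L\)-graphs one can compute a finite set
\(L^*\supseteq L\), a group \(\Gamma\le\Sym(L^*)\), an \(L^*\)-graph \(B\), and
rationals \(a,\eta>0\) and \(b\), such that \(g=\sum_{\gamma\in\Gamma}B^\gamma\)
is \(\eta\)-firm and \(\Lambda(g)=a\mu(f)+b\). Moreover, there are
\(y\in(0,1)\) and a weighted \((L^*\setminus L)\)-graph \(G_0\) of mass one with
\begin{equation}\label{eq:orbit-host}
  t\bigl(g,\,yG\sqcup(1-y)G_0\bigr)=a\,t(f,G)+b
\end{equation}
for every proper weighted \(L\)-graph \(G\) of mass one.
\end{theorem}

\subsection{The pads}

Fix \(L\) and an integer \(r\ge2\). We shall extend every proper \(r\)-vertex
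\(L\)-graph \(F\) to a form whose optimum is rational and is attained on a host
that does not depend on \(F\).

Let \(D\) be a vertex-transitive graph containing every \(r\)-vertex graph as an
induced subgraph. For example, if \(D_0\) is the disjoint union of all graphs on
\([r]\), take the Cayley graph of \(\mathbb F_2^{V(D_0)}\) with connection set
\(\{e_u+e_v:uv\in E(D_0)\}\); its basis vectors induce \(D_0\). Let \(J\) be the
graph on \(L\times V(D)\) in which \((\ell,u)\) and \((\ell',v)\) are adjacent
when \(\ell\ne\ell'\) and \(uv\in E(D)\). Label each vertex by its first
coordinate, and put \(N=|V(J)|\ge r\). Then \(J\) is proper, and every proper
\(r\)-vertex \(L\)-graph has an induced map into \(J\).

Form \(J^+\) by attaching a pendant vertex \(v^*\) to each \(v\in V(J)\) and
giving each \(v^*\) its own new label. Let \(L^+\) be the enlarged label set. In
an \(L^+\)-graph, the vertices with labels in \(L\) are \emph{data} vertices and
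the others are \emph{markers}. The \emph{pad} is \(P=J^+(2)\). With weight
\(1/N\) on every vertex of \(J^+\) we have \(t(P,J^+)=N^{-4N}\), because the
labels fix the images of the markers, and these fix the remaining images. For a
proper \(r\)-vertex \(L\)-graph \(F\), put
\[
  F^{\sym}=\sum_{\pi\in\Sym(L)}F^\pi,\qquad \tau_F=t(F^{\sym},J^+).
\]
The number \(\tau_F\) is positive and rational. The next lemma says that a gain
for \(F^{\sym}\) forces a proportional loss for the pad.

\begin{lemma}[Rigidity of a pad]\label{lem:pad}
One can compute a positive integer \(C=C(L,r)\) with the following property. Let
\(G\) be a weighted \(L^+\)-graph with data mass one and marker mass one, and put
\(\delta=1-N^{4N}t(P,G)\). Then \(0\le\delta\le1\), \(\iota(G)\le C\delta\), and
\(t(F^{\sym},G)\le\tau_F(1+C\delta)\) for every proper \(r\)-vertex \(L\)-graph
\(F\).
\end{lemma}
\begin{proof}
Let \(\iota_*\) be the contribution of the markers to \(\iota(G)\). By
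\eqref{eq:tilde} and AM--GM, the induced maps of the \(2N\) markers of \(P\) have
total weight at most \(N^{-2N}(1-\iota_*/2)\). Given such a map, let \(X_v\)
consist of the data vertices whose label, and whose adjacencies to the marker
images, are those required of a clone of \(v\). These sets are disjoint. The
extensions to \(P\) are the induced maps of \(J(2)\) that send the clones of each
\(v\) into \(X_v\). By Lemma~\ref{lem:double} they have weight at most
\(N^{-2N}\). Hence \(\delta\ge\iota_*/2\ge0\).

If \(\delta>1/2\), the assertions hold for large \(C\), since \(\iota(G)\le2\)
and \(t(F^{\sym},G)\le|L|!\). Otherwise choose a map of the markers whose
extensions have weight at least \((1-\delta)N^{-2N}\), and apply
Lemma~\ref{lem:double} to its sets \(X_v\). Since \(J\) is proper, an inner data
edge either has an end outside these sets or disagrees with \(J\). Thus
\(\iota(G)\le\iota_*+3\delta\le5\delta\).

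Put \(u_v=Nx(X_v)\), and let \(Q(u)\) be the value of \(t(F^{\sym},J)\) when
\(v\) has weight \(u_v/N\). Separating the maps that leave \(\bigcup_vX_v\) or
use a pair disagreeing with \(J\), we get
\[
  t(F^{\sym},G)\le Q(u)+|L|!\,(r+r^2)\delta .
\]
The polynomial \(Q\) has nonnegative coefficients. It is invariant under
\(\Sym(L)\times\Aut(D)\), which acts transitively on \(V(J)\). So all its partial
derivatives at \((1,\dots,1)\) equal the same number \(c\ge0\). By Taylor's
theorem on \([0,N]^{V(J)}\), there is a constant \(C'\), computable from the
coefficients of \(Q\), with
\[
  Q(u)\le\tau_F+c\sum_v(u_v-1)+C'\sum_v(u_v-1)^2\le\tau_F+2N^2C'\delta .
\]
Here we used \(\sum_vu_v\le N\). There are only finitely many \(F\), so we can
choose one \(C\) for all of them.
\end{proof}

Put \(d=4N-r\) and \(M=2(1+C)(d+1)3^d\). Take \(M\) disjoint copies of \(L^+\),
called \emph{blocks}, and let a subscript \((i)\) indicate that the labels are
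taken in block \(i\). Define
\[
  R_F=\sum_{i=1}^M\Bigl(F^{\sym}_{(i)}\sqcup\bigsqcup_{j\ne i}P_{(j)}\Bigr).
\]
Thus one block receives \(F\) and every other block receives a pad.

\begin{lemma}[Absorbing a graph]\label{lem:absorb}
As \(F\) ranges over the proper \(r\)-vertex \(L\)-graphs, the forms \(R_F\) have
the same order and a common maximizer. They are \((2CM)^{-1}\)-firm, and the
numbers \(\Lambda(R_F)\) are computable rationals.
\end{lemma}
\begin{proof}
Let \(G\) have mass one. By continuity we may assume that every label has
positive mass. Let \(X\) and \(Y=1-X\) be the total data and marker masses.
Write \(Xx_i/M\) and \(Yy_i/M\) for these masses in block \(i\), so that
\(\sum x_i=\sum y_i=M\). Let \(G_i\) be the part of \(G\) in block \(i\), with its
data and its markers each rescaled to mass one, and let \(\delta_i\) be its
deficit in Lemma~\ref{lem:pad}. Ignoring the adjacencies between blocks, we have
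\begin{equation}\label{eq:absorb}
  t(R_F,G)\le\tau_FN^{-4N(M-1)}(X/M)^{r+2N(M-1)}(Y/M)^{2N(M-1)}\,\Phi,
\end{equation}
where
\[
  \Phi=\sum_ix_i^r(1+C\delta_i)\prod_{j\ne i}(x_jy_j)^{2N}(1-\delta_j).
\]
Put \(z_j=((2N-r)x_j+2Ny_j)/d\), so that \(\sum z_j=M\). By AM--GM,
\(\prod_jx_j^r\le1\) and \(x_j^{2N-r}y_j^{2N}\le z_j^d\). This gives the first
inequality in
\[
  \Phi\le\sum_i(1+C\delta_i)\prod_{j\ne i}z_j^d(1-\delta_j)
      \le M-\frac12\sum_i\delta_i .
\]
Both sides of the second inequality are affine in each \(\delta_i\), so it
suffices to check it on \(\{0,1\}^M\). At the origin it is Lemma~\ref{lem:omit}.
At any other point of \(\{0,1\}^M\) at most one summand survives, and that summand
is at most \((1+C)3^d\le M/2\).

Since \(\iota(G)\le\sum_i\iota(G_i)\le C\sum_i\delta_i\), it follows that
\(\Phi\le M(1-\iota(G)/(2CM))\). The factor preceding \(\Phi\) in
\eqref{eq:absorb} is maximized at a rational \(X\) that does not depend on \(F\).
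Take \(M\) disjoint copies of \(J^+\), one in each block, and spread this mass
\(X\) equally over the data vertices and \(1-X\) equally over the markers. For
this host, \eqref{eq:absorb} is an equality and \(\Phi=M\), whatever \(F\) is.
\end{proof}

We also need to give different terms of a sum different sets of labels, without
changing their relative contributions.

\begin{lemma}[Selectors]\label{lem:select}
For every \(s\) one can compute \(\frac12\)-firm forms \(S_1,\dots,S_s\) of the
same order, with a common maximizer and a common rational value of \(\Lambda\).
Each is a sum of edgeless graphs having exactly two vertices of every label that
they use, and no two of the graphs in these \(s\) sums use the same set of
labels.
\end{lemma}
\begin{proof}
Let \(n=\max\{s,405\}\), and take the labels \((i,0)\) and \((i,1)\) for
\(i\in\Z/n\Z\). Let \(E_{i,j}\) be the edgeless graph with two vertices of every
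label except \((i,0)\) and \((i+j,1)\). Put \(S_j=\sum_iE_{i,j}\). Given \(j\) and
a host \(G\) of mass one, put \(z_i=(\tilde y_{(i,0)}+\tilde y_{(i+j,1)})/2\). By
\eqref{eq:tilde}, \(\sum z_i\le(1-\iota(G)/2)/2\). AM--GM and
Lemma~\ref{lem:omit} with \(d=4\), after rescaling, give
\[
  t(S_j,G)\le\sum_i\prod_{i'\ne i}z_{i'}^4
  \le n(2n)^{-4(n-1)}\bigl(1-\iota(G)/2\bigr).
\]
The edgeless host in which all labels have equal mass gives equality for every
\(j\).
\end{proof}

\subsection{A single orbit}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
Choose \(r\ge2\) at least as large as the order of every graph in \(f\). Let
\(F_1,\dots,F_s\) be all proper \(L\)-graphs on the vertex set \([r]\). In a proper
host of mass one, \(r\) samples span exactly one \(F_j\). So we can find a rational
\(c\) and rationals \(w_j\ge1\) such that \(h_0=\sum_jw_jF_j\) satisfies
\(t(h_0,G)=t(f,G)+c\) on all such hosts.

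Let \(G\) be any host of mass one, and obtain \(G'\) by deleting its inner edges.
A map \([r]\to V(G)\) whose image contains no inner edge contributes equally to
\(t(h_0,G)\) and \(t(h_0,G')\). Any other map contributes nothing to the former
and at least its weight to the latter. Hence
\(t(h_0,G)\le t(h_0,G')-\iota(G)\). It follows that \(\Lambda(h_0)=\mu(f)+c\).
As \(\Lambda(h_0)\le\max_jw_j\), the form \(h_0\) is \((\max_jw_j)^{-1}\)-firm.

We now make all terms isomorphic. For \(1\le i<s\), take a fresh set of \(M\)
blocks, and let \(R^i_F\) be the form \(R_F/\Lambda(R_F)\) on these blocks. With
the indices of the \(F_j\) read modulo \(s\), put
\[
  h_i=\sum_{j=1}^sw_j\,F_j\sqcup R^1_{F_{j+1}}\sqcup\dots\sqcup R^i_{F_{j+i}} .
\]
By Lemma~\ref{lem:absorb}, each passage from \(h_{i-1}\) to \(h_i\) is an instance
of Lemma~\ref{lem:adjoin}. Every graph in the expansion of \(h_{s-1}\) is a
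disjoint union of one copy of each of \(F_1,\dots,F_s\) and \((s-1)(M-1)\) pads.
The labels of each piece are renamed injectively, and different pieces use
disjoint label sets. So all these graphs are injective relabellings of one
another.

Clear denominators to write a positive multiple of \(h_{s-1}\) as
\(B_1+\dots+B_p\), with repetitions allowed. Take selectors \(S_1,\dots,S_p\) on
fresh labels and put \(h=\sum_jB_j\sqcup S_j\). This is one more instance of
Lemma~\ref{lem:adjoin}. Altogether, \(h\) is \(\eta\)-firm and
\(\Lambda(h)=a\mu(f)+b\), for computable rationals \(a,\eta>0\) and \(b\), and
\(h\) satisfies an identity of the form \eqref{eq:orbit-host}. Let \(A\) be its
label set. We can write
\[
  h=\sum_{\rho\in R}B_0^\rho,
\]
where \(B_0\) is a graph whose set of used labels is \([k]\), and
\(R\subseteq A^k\) is a set of injective tuples. Because of the selectors,
different tuples in \(R\) have different underlying sets.

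Apply Theorem~\ref{thm:HO}, and put \(L^*=A^*\) and \(\Gamma=\Aut(A^*,R^*)\). The
underlying set of a tuple \(\rho\in R\) contains no other tuple of \(R\). Hence
\(\rho'\circ\rho^{-1}\) is an isomorphism of induced substructures for all
\(\rho,\rho'\in R\). By (i), \(R\) lies in a single \(\Gamma\)-orbit
\(O\subseteq R^*\), and \(O\cap A^k=R\). Put \(h^*=\sum_{\rho\in O}B_0^\rho\).
Then \(t(h^*,G)=t(h,G)\) whenever all labels of \(G\) lie in \(A\).

We claim that every weighted \(L^*\)-graph \(G\) of mass one satisfies
\begin{equation}\label{eq:convex}
  t(h^*,G)+\eta\Lambda(h)\,\iota(G)\le\Lambda(h).
\end{equation}
We use the support reduction familiar from hypergraph Lagrangians~\cite{FR}.
Suppose that two labels of positive mass occur together in no tuple of \(R^*\).
Let \(z_0\) be their total mass, and rescale their classes to masses \(z\) and
\(z_0-z\). The left side of \eqref{eq:convex} is a nonnegative combination of
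powers of \(z\) and powers of \(z_0-z\), so it is convex on \([0,z_0]\). We can
therefore delete one of the two classes, and give its mass to the other, without
decreasing it. Repeat until no such pair remains. By (ii), an element of
\(\Gamma\) moves the remaining labels into \(A\), and this renaming does not change
the left side. Now \eqref{eq:convex} is the firmness of \(h\).

Thus \(\Lambda(h^*)=\Lambda(h)\), and \(h^*\) is \(\eta\)-firm. Take
\(B=B_0^\rho\) for any \(\rho\in R\). Then
\(\sum_\gamma B^\gamma=(|\Gamma|/|O|)h^*\), and rescaling \(a\) and \(b\)
completes the proof.
\end{proof}

\section{Removing the labels}\label{sec:frame}

We next attach the labelled graph to a large blow-up of a fixed graph \(T\). The
label of a vertex is recorded by its neighbourhood in the blow-up, and the
automorphisms of \(T\) produce the sum over \(\Gamma\). The upper bound is a
stability argument in the spirit of Hatami, Hirst and Norine~\cite{HHN}.

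\begin{theorem}\label{thm:frame}
Let \(\Gamma\le\Sym(L)\), let \(B\) be an \(L\)-graph with \(k\ge1\) vertices, and
suppose that \(g=\sum_{\gamma\in\Gamma}B^\gamma\) is \(\eta\)-firm for a rational
\(\eta\). From these data one can compute an unlabelled graph \(H\) and a rational
\(a>0\) with \(\ind(H)=a\Lambda(g)\).
\end{theorem}

\subsection{The frame}

Graphs whose automorphisms induce a prescribed permutation group are
classical~\cite{Bouwer}. We use the following version. Let \(T_0\) have vertices
\(v_\ell\) and \((\gamma,\ell)\) for \(\ell\in L=\{1,\dots,|L|\}\) and
\(\gamma\in\Gamma\). Make each row \(\{\gamma\}\times L\) a clique, and join
\((\gamma,\ell)\) to \(v_{\gamma(\ell)}\). Give \(v_\ell\) colour \(0\) and
\((\gamma,\ell)\) colour \(\ell\). A colour-preserving automorphism maps the row of
the identity to the row of some \(\gamma\), and so maps each \(v_\ell\) to
\(v_{\gamma(\ell)}\). Left multiplication shows that every \(\gamma\in\Gamma\)
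arises in this way.

Obtain \(T\) by extending each vertex of colour \(c\), with its own new vertices,
to a clique of order \(|V(T_0)|+2+c\). These are the only maximal cliques with
more than \(|V(T_0)|\) vertices. In each of them, only the original vertex has a
neighbour outside. Hence the automorphisms of \(T\) restrict to exactly the
colour-preserving automorphisms of \(T_0\), and \(\Aut(T)\) acts on \(L\) through a
surjection onto \(\Gamma\). Every vertex of \(T\) lies in a clique of order at
least \(|L|+2\).

A \emph{type} is an element of the disjoint union of \(V(T)\) and \(L\). Those in
\(V(T)\) are \emph{frame types}. Put \(A_i=N_T(i)\) for \(i\in V(T)\), and
\(A_\ell=\{v_\ell\}\) for \(\ell\in L\). These sets are pairwise distinct. Indeed,
two vertices of the same attached clique are adjacent, and a vertex has at least
two neighbours in its own attached clique and at most one in any other. The group
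\(\Aut(T)\) acts on types, and \(A_{\alpha(\sigma)}=\alpha(A_\sigma)\).

Let \(m\) be a large even integer. Define \(H\) by taking \(T(m)\sqcup B\), joining
each vertex of \(B\) with label \(\ell\) to all clones of \(v_\ell\), and forgetting
the labels. Put \(q=|V(T)|\) and \(n=qm+k\). Split \(T(m)\) into \(m\)
\emph{layers}, each a copy of \(T\). Every vertex of \(H\) has an evident type
\(\sigma\), and its neighbourhood in each layer is the copy of \(A_\sigma\).

Suppose now that the vertices of an unlabelled host \(G\) have been assigned
types. If \(v\) has frame type \(i\), we expect \(u\) to be adjacent to \(v\)
exactly when \(i\in A_{\tp(u)}\). If this fails, we call both \((u,v)\) and
\((v,u)\) \emph{wrong}. A \emph{defect} is a wrong pair, or an adjacent pair of
vertices with the same type in \(L\). A map \(\varphi:V(H)\to V(G)\) is
\emph{canonical} if there is \(\alpha\in\Aut(T)\) with
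\(\tp(\varphi(w))=\alpha(\tp(w))\) for all \(w\).

\begin{lemma}\label{lem:defect}
Let \(\psi:T\to G\) be an induced map whose image contains no defect. Then
\(\alpha(i)=\tp(\psi(i))\) defines an automorphism of \(T\). If a vertex \(u\) forms
no wrong pair with the image, and is adjacent to \(\psi(i)\) exactly when
\(i\in A_\sigma\), then \(\tp(u)=\alpha(\sigma)\). Consequently, an induced map
\(H\to G\) whose image contains no defect is canonical.
\end{lemma}
\begin{proof}
Consider a clique without defects that contains a vertex of type \(\ell\in L\). It
has at most one vertex of each type in \(L\). Its other vertices have type
\(v_\ell\), so there is at most one of them. Its order is thus at most \(|L|+1\).
It follows that all \(\psi(i)\) have frame types. Then \(\alpha\) is an induced map
\(T\to T\), and it is injective because the sets \(A_i\) are distinct. The
hypotheses on \(u\) give \(A_{\tp(u)}=\alpha(A_\sigma)=A_{\alpha(\sigma)}\). For the
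last assertion, apply this to one layer and to every vertex outside it.
\end{proof}

Write \(t(H,G\mid w\mapsto u)\) for the total weight of the induced maps sending
\(w\) to \(u\), with the factor for \(w\) omitted. If every vertex is well used by
\(H\), there is an assignment of types with few defects at every vertex.

\begin{lemma}[Assigning types]\label{lem:types}
Put \(\omega=(\log m/m)^{1/2}\). Let \(G\) have mass one, and suppose that for every
\(u\in V(G)\) there is \(w(u)\in V(H)\) with
\[
  t(H,G\mid w(u)\mapsto u)\ge q^{-qm}(3n)^{-k}.
\]
If \(m\) is large, then types can be assigned so that every vertex forms defects
with a set of mass \(O(\omega)\). The implied constant and the lower bound on \(m\)
are computable from \(q\) and \(k\).
\end{lemma}
\begin{proof}
All constants below are explicit functions of \(q\) and \(k\). Fix \(u\), and let
\(\sigma_u\) be the type of \(w(u)\). Choose \(m-1\) layers that avoid \(w(u)\). Call
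one of them the anchor, and arrange the others in pairs. Given a map of the anchor,
let \(V_i^u\) consist of the vertices whose adjacencies to the anchor images and to
\(u\) are those required of a clone of \(i\). These sets are disjoint, since the
\(A_i\) are distinct. Let \(\beta\) be the weight of the induced maps of \(T(2)\)
that send the clones of each \(i\) into \(V_i^u\), and choose the map of the anchor
to maximize \(\beta\). Then \(\beta^{(m-2)/2}\ge q^{-qm}(3n)^{-k}\), so
\(\beta\ge(1-O(\omega^2))q^{-2q}\). By Lemma~\ref{lem:double},
\(x(V_i^u)=1/q+O(\omega)\), and the pairs in the sets \(V_i^u\times V_j^u\) that
disagree with \(T\) have weight \(O(\omega)\). By definition, \(u\) is adjacent to
all of \(V_i^u\) if \(i\in A_{\sigma_u}\), and to none of it otherwise.

Fix one of these systems of sets as a reference, and call it \((V_i)\). To compare
it with \((V_i^u)\), choose \(z_i\in V_i^u\) independently. With probability
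\(1-O(\omega)\), each \(z_i\) lies in some \(V_{\alpha(i)}\), and the adjacency of
each pair \(z_i,z_j\) agrees with those of both \(i,j\) and \(\alpha(i),\alpha(j)\)
in \(T\). In that event \(\alpha\in\Aut(T)\). If we resample \(z_i\) alone, we again
get an automorphism with probability \(1-O(\omega)\). Two permutations that agree
outside \(i\) also agree at \(i\). So two independent copies of \(\alpha(i)\) are
defined and equal with probability \(1-O(\omega)\), and \(\alpha(i)\) takes a single
value \(\alpha_u(i)\) with probability \(1-O(\omega)\). For large \(m\) it follows
that \(\alpha_u\in\Aut(T)\) and
\(x(V_i^u\mathbin\triangle V_{\alpha_u(i)})=O(\omega)\).

Give \(u\) the type \(\alpha_u(\sigma_u)\). Up to mass \(O(\omega)\), its
neighbourhood is then the union of the \(V_j\) with \(j\in A_{\tp(u)}\). If
\(u\in V_i\) and \(\tp(u)\ne i\), then \(A_{\tp(u)}\) and \(A_i\) differ at some
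\(j\). So \(u\) lies in pairs of \(V_i\times V_j\) that disagree with \(T\), with
partners of mass \(1/q-O(\omega)\). Such vertices \(u\) therefore have total mass
\(O(\omega)\). Hence the vertices of type \(i\) form a set differing from \(V_i\) by
mass \(O(\omega)\), and the types in \(L\) have total mass \(O(\omega)\). The
description of the neighbourhoods now gives the lemma.
\end{proof}

\subsection{A single graph}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
Put \(s=|\Aut(T)|\), \(\kappa=(s/|\Gamma|)\,m^{qm}k^kn^{-n}\) and
\(Z_*=\kappa\Lambda(g)\). By Lemma~\ref{lem:ind}, it suffices to prove that
\(\Lambda(H)=Z_*\) for a computable \(m\).

For a host \(G\) with types, let \(U_i\) be the set of vertices of frame type
\(i\), and let \(G_L\) be the \(L\)-graph on the remaining vertices. The canonical
maps that preserve adjacency and nonadjacency inside \(B\) have total weight
\begin{equation}\label{eq:Z}
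  Z=\frac{s}{|\Gamma|}\,t(g,G_L)\prod_{i\in V(T)}x(U_i)^m .
\end{equation}

For the lower bound, let \(G\) be a weighted \(L\)-graph of mass one. Form
\(\widehat G\) from \((k/n)G\) and a copy of \(T\) with all weights \(m/n\), by
joining each vertex with label \(\ell\) to \(v_\ell\). This host has mass one and no
wrong pairs. Every map counted in \eqref{eq:Z} is therefore induced, and
\begin{equation}\label{eq:lower}
  t(H,\widehat G)\ge\kappa\,t(g,G).
\end{equation}
Thus \(\Lambda(H)\ge Z_*\). Using \(B\) itself as a host gives
\(\Lambda(g)\ge k^{-k}\), and so
\[
  Z_*\ge m^{qm}n^{-n}\ge q^{-qm}(3n)^{-k}.
\]

Let \(\varepsilon=O(\omega)\) be the bound in Lemma~\ref{lem:types}, and put
\(\xi=n^s\bigl((q^2+sq)\varepsilon\bigr)^{m-s-2}\). Since \(\varepsilon\) tends to
zero at an explicit rate, we can compute an even \(m>s+2\) to which that lemma
applies and for which
\begin{equation}\label{eq:m}
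  4qn^3\xi\le\eta\,q^{-qm}(3n)^{-k}\le\eta Z_* .
\end{equation}

Suppose that some host \(G\) of mass one has \(\theta=t(H,G)>Z_*\). Keep its
underlying graph, choose the weights to maximize \(\theta\), and delete the
vertices of weight zero. The partial derivatives of \(\theta\) are then equal, so
Euler's identity gives \(\sum_wt(H,G\mid w\mapsto u)=n\theta\) for every \(u\).
Choose \(w(u)\) with \(t(H,G\mid w(u)\mapsto u)\ge\theta\), and assign types by
Lemma~\ref{lem:types}. Let \(\delta\) be the total weight of the wrong pairs, and
put \(\iota=\iota(G_L)\).

We first bound the induced maps that are not canonical. Prescribe the images of at
most two vertices of \(H\). We claim that the noncanonical induced maps \(\varphi\)
with these images have total weight at most \(\xi\), the prescribed factors being
omitted. For each \(\alpha\in\Aut(T)\) there is a vertex \(w_\alpha\) with
\(\tp(\varphi(w_\alpha))\ne\alpha(\tp(w_\alpha))\). There are at most \(n^s\) choices
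of these vertices. Fix a choice, and fix their images; the possible images of the
unprescribed ones have total weight at most one. At least \(m-s-2\) layers contain
no vertex whose image has been fixed. By Lemma~\ref{lem:defect}, the image of each
such layer either contains a defect or forms a wrong pair with some
\(\varphi(w_\alpha)\). The maps of one layer with this property have weight at most
\((q^2+sq)\varepsilon\), which proves the claim. Every noncanonical induced map sends
some pair of vertices to a defect. Hence all such maps have total weight at most
\(n^2\xi(\delta+\iota)\).

We next show that the wrong pairs lose at least as much as they gain. The canonical
induced maps have weight \(Z-Z'\), where \(Z'\) is the weight of the maps counted in
\eqref{eq:Z} that are not induced. By the claim and \eqref{eq:m}, the maps counted in
\eqref{eq:Z} that send \(w(u)\) to \(u\) have weight at least
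\(x_u(\theta-\xi)\ge x_u\theta/2\). Let \(W_i(u)\) be the set of vertices of \(U_i\)
that form a wrong pair with \(u\). Fix \(w\in V(H)\), a frame type \(i\), and a layer
avoiding \(w\). For a map \(\varphi\) counted in \eqref{eq:Z}, with automorphism
\(\alpha\), let \(w'\) be the vertex of type \(\alpha^{-1}(i)\) in this layer. Given
\(\alpha\) and all other images, \(\varphi(w')\) is a random vertex of \(U_i\). If it
lies in \(W_i(\varphi(w))\), then \(\varphi\) is not induced. Therefore
\[
  Z'\ge\frac\theta2\sum_{u:\,w(u)=w}x_u\,x(W_i(u)).
\]
Sum over the \(nq\) choices of \(w\) and \(i\). The wrong pairs whose second vertex
has a frame type have weight at least \(\delta/2\), so \(nqZ'\ge\theta\delta/4\). By
\eqref{eq:m}, \(Z'\ge n^2\xi\delta\). We conclude that
\[
  \theta\le Z-Z'+n^2\xi(\delta+\iota)\le Z+\eta Z_*\iota .
\]

Finally, let \(y\) be the mass of \(G_L\). If \(y>0\), rescaling \(G_L\) to mass one
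does not decrease \(\iota\), so firmness gives
\(t(g,G_L)\le y^k\Lambda(g)(1-\eta\iota)\). This also holds if \(y=0\). By weighted
AM--GM, \(y^k\prod_ix(U_i)^m\le m^{qm}k^kn^{-n}\). Hence
\(Z\le Z_*(1-\eta\iota)\) and \(\theta\le Z_*\), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conversion}]
Apply Theorem~\ref{thm:frame} to the form \(g\) given by Theorem~\ref{thm:orbit}.
\end{proof}

\section{Prescribed values}\label{sec:values}

It remains to construct multipartite problems with the required optima. We describe
them as polynomials in sampling statistics, which is permitted by the remark at the
start of Section~\ref{sec:prelim}.

\subsection{Algebraic numbers}

We make the desired number a stationary value, and then correct the second derivative
by a term that vanishes there together with its first derivative. This is a
one-variable form of the device in~\cite[Theorem~3.1]{XY}.

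\begin{lemma}\label{lem:algebraic}
Every real algebraic number \(\alpha\) equals \(\mu(f)\) for some \(f\).
\end{lemma}
\begin{proof}
Let \(p\) be the minimal polynomial of \(\alpha\), and choose \(u\in\Q[X]\) with
\(u(\alpha)p'(\alpha)=1\). For a large integer \(C\), the polynomial
\(Q=X-up-Cp^2\) satisfies \(Q(\alpha)=\alpha\), \(Q'(\alpha)=0\) and
\(Q''(\alpha)<0\). So there are rationals \(c<\alpha<c'\) such that the maximum of
\(Q\) on \([c,c']\) is \(\alpha\). Take two labels, and let \(f\) represent
\(Q(c+(c'-c)y)\), where \(y\) is the mass of the first label.
\end{proof}

\subsection{A logarithm}

For a transcendental value we use a problem whose optimum is approached by nested
neighbourhoods, with a limiting degree distribution that has a continuous part. The
upper bound completes a square with the cubic spline kernel.

\begin{lemma}\label{lem:log}
For some \(f\) on three labels, \(\mu(f)\) is a positive rational multiple of
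\(\log2-1/15\).
\end{lemma}
\begin{proof}
Write \(z_+=\max\{z,0\}\). For \(s,x,y\in[0,1]\), put
\begin{gather*}
  \psi(s)=\frac{8(1+s)^{-3}+s^2-2s}{26},\qquad
  \phi(x)=\int_0^1(x-s)_+\psi(s)\,ds,\\
  K(x,y)=\int_0^1(x-s)_+(y-s)_+\,ds .
\end{gather*}
Direct integration gives
\[
  \phi(x)=\frac{2}{13(1+x)}+p(x),\qquad 12K(x,y)=|x-y|^3+K_0(x,y),
\]
where \(p\in\Q[x]\) and \(K_0(x,y)=3x^2y+3xy^2-x^3-y^3\).

First consider proper hosts whose three label classes \(U,V,W\) each have mass one.
Choose \(u,u'\in U\) independently. Let \(X,X'\) be the masses of their neighbourhoods
in \(V\), and let \(Y\) be the mass of the neighbourhood of \(u\) in \(W\). Let \(S\) be
the mass of the vertices of \(V\) adjacent to \(u\) but not to \(u'\), and define \(S'\)
symmetrically. Put
\[
  \Psi=2\,\E\Bigl[\tfrac2{13}\bigl(2Y-(1+X)Y^2\bigr)+p(X)\Bigr]
       -\tfrac1{12}\,\E\bigl[S^3+(S')^3+K_0(X,X')\bigr].
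\]
We have \(2Y-(1+X)Y^2\le1/(1+X)\), with equality when \(Y=1/(1+X)\). Since
\(X-X'=S-S'\), we also have \(S^3+(S')^3\ge|X-X'|^3\), with equality when \(SS'=0\).
Writing \(\chi(s)=\E(X-s)_+\), we obtain
\begin{equation}\label{eq:square}
  \Psi\le2\,\E\phi(X)-\E K(X,X')=\int_0^1(2\psi\chi-\chi^2)\,ds\le\int_0^1\psi^2\,ds .
\end{equation}

This bound is sharp. The function \(-\psi'(s)=(24(1+s)^{-4}+2-2s)/26\) is positive and
decreasing on \([0,1]\), and it equals one at \(s=0\). So there is a law on \([0,1]\)
with \(\Pr(X>s)=-\psi'(s)\) for \(0\le s<1\). As \(\psi(1)=0\), this law has
\(\chi=\psi\). Round it to a fine finite grid, and give \(U\) one vertex for each grid
point \(x\), weighted by its probability. Let \(V\) and \(W\) be suitable finite
partitions of \([0,1]\) into intervals, weighted by length. Join the vertex \(x\) to the
intervals making up \([0,x]\) in \(V\), and to those making up \([0,1/(1+x)]\) in \(W\).
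The first inequality in \eqref{eq:square} is then an equality, and \(\chi\to\psi\)
uniformly as the grid is refined. Hence
\[
  \sup\Psi=\int_0^1\psi^2\,ds
  =\frac1{676}\Bigl(\frac{62}5+(16\log2-14)+\frac8{15}\Bigr)
  =\frac4{169}\Bigl(\log2-\frac1{15}\Bigr)>0 .
\]

For some \(r\), the quantity \(\Psi\) is the expectation of a rational-valued function
of the graph spanned by \(r\) independent samples from each class. So \(\Psi=t(f,G)\),
where every graph in \(f\) has exactly \(r\) vertices of each label. Rescaling the
classes to masses \(y_1,y_2,y_3\) multiplies \(t(f,G)\) by \((y_1y_2y_3)^r\). It follows
that \(\mu(f)=27^{-r}\sup\Psi\).
\end{proof}

\subsection{Diophantine equations}

We need a multipartite version of the theorem of Hatami and Norine~\cite{HN}. Like
them, we reduce from Hilbert's tenth problem. The use of spectral power sums to
represent integers follows Blekherman, Raymond and Wei~\cite{BRW}.

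\begin{lemma}\label{lem:dioph}
From \(D\in\Z[X_1,\dots,X_v]\) one can compute \(f\) with \(\mu(f)\ge0\), such that
\(\mu(f)>0\) if and only if \(D\) has a zero in positive integers.
\end{lemma}
\begin{proof}
Take two labels for each variable, and consider one such pair in a host. Let \(A\) be
the matrix indexed by the two classes that has entry \(\sqrt{x_ux_w}\) at each edge
\(uw\) and zero elsewhere. If \(\sigma_h\) are its singular values, put
\(p_j=\tr(AA^{\mathsf T})^{2j}=\sum_h\sigma_h^{4j}\) for \(j=1,2,3\). This is the weight
of the closed walks of length \(4j\) that start in the first class and alternate between
the two, so it is a sampling statistic. When \(p_1>0\), put
\(b_h=\sigma_h^4p_1/p_2\) and
\[
  \nu=\frac{p_1^2}{p_2}=\sum_hb_h=\sum_hb_h^2\ge1,\qquad
  \Delta=\frac{p_1^3p_3}{p_2^3}-\nu=\sum_hb_h(b_h-1)^2 .
\]
Round \(b_h\) to zero if \(b_h<1/2\), and to one otherwise. In both cases the error is at
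most \(2b_h|b_h-1|\). By Cauchy--Schwarz, the sum \(n\) of the rounded values is an
integer with
\begin{equation}\label{eq:round}
  |\nu-n|\le2\sqrt{\nu\Delta}.
\end{equation}

Use a subscript \(i\) for the quantities belonging to the \(i\)th variable, and put
\(\Pi=(\nu_1\cdots\nu_v)^{d}\), where \(d\ge1\) bounds the degree of \(D\). From the
coefficients of \(D\), compute an integer \(C\ge1\) such that
\[
  |D(\nu_1,\dots,\nu_v)-D(n_1,\dots,n_v)|\le C\,\Pi\max_i|\nu_i-n_i|
\]
whenever all \(\nu_i\ge1\) and \(|\nu_i-n_i|\le1\). For hosts with all \(p_{i,1}>0\),
define
\[
  \Psi=1-4D(\nu_1,\dots,\nu_v)^2-16C^2\Pi^2\sum_i\nu_i\Delta_i .
\]
If \(\Psi>0\), then \(|D(\nu_1,\dots,\nu_v)|<1/2\), and \eqref{eq:round} gives
\(C\Pi|\nu_i-n_i|<1/2\) for all \(i\). Thus the \(n_i\) are positive and the integer
\(D(n_1,\dots,n_v)\) is zero. Conversely, given a zero in positive integers, put a
matching of \(n_i\) edges between the \(i\)th pair of labels and use uniform weights.
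Then \(\nu_i=n_i\), \(\Delta_i=0\) and \(\Psi=1\).

Multiply \(\Psi\) by a power of \(\prod_ip_{i,1}p_{i,2}\) so large that the result is a
polynomial in the \(p_{i,j}\) divisible by every \(p_{i,1}\). Let \(f\) represent this
polynomial. Then \(t(f,G)\) has the sign of \(\Psi\) when all \(p_{i,1}>0\), and it
vanishes on every other host, including the edgeless ones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (a) follows from Theorem~\ref{thm:conversion} and Lemma~\ref{lem:algebraic}; for the
assertion about \(K\), take \(\alpha\) to be a primitive element. Part (b) follows in the
same way from Lemma~\ref{lem:log}, since \(\log2\) is transcendental by the
Hermite--Lindemann theorem.

For (c), apply Theorem~\ref{thm:conversion} to the combination in Lemma~\ref{lem:dioph}.
From \(D\) we compute \(H\) and a rational \(b\) such that \(\ind(H)\ge b\), with equality
exactly when \(D\) has no zero in positive integers. The latter property is undecidable by
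Matiyasevich's theorem~\cite{Mat}.

For (d), apply Theorems~\ref{thm:orbit} and~\ref{thm:frame} to \(f=0\) with \(L=\{1,2\}\).
For \(0\le z\le1/2\), let \(G_z\) have one vertex of label \(1\) and weight \(1/2\), a
neighbour of label \(2\) and weight \(z\), and an isolated vertex of label \(2\) and weight
\(1/2-z\). By \eqref{eq:orbit-host}, each \(G'_z=yG_z\sqcup(1-y)G_0\) is a maximizer of
\(g\). By \eqref{eq:lower}, each \(\widehat{G'_z}\) is a maximizer of \(H\). The label masses
do not depend on \(z\), so the edge density of \(\widehat{G'_z}\) is a constant plus
\((ky/n)^2z\). Large blow-ups of these weighted graphs show that \(I(H,x)=\ind(H)\) on an
interval of positive length.
\end{proof}

\section*{Statement on AI}
This paper, including its proofs, was written by an AI system.

\begin{thebibliography}{99}
\bibitem{BHLP} J.~Balogh, P.~Hu, B.~Lidick\'y and F.~Pfender. Maximum density of induced
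5-cycle is achieved by an iterated blow-up of 5-cycle. \emph{European J. Combin.},
52:47--58, 2016.
\bibitem{BLL} J.~Balogh, B.~Lidick\'y and H.~Luo. Local maximum of inducibility profiles.
arXiv:2605.15021, 2026.
\bibitem{BRW} G.~Blekherman, A.~Raymond and F.~Wei. Undecidability of polynomial
inequalities in weighted graph homomorphism densities. \emph{Forum Math. Sigma}, 12:e40, 2024.
\bibitem{Six} L.~Bodn\'ar, J.~Gao, J.~Le\'on, X.~Liu, O.~Pikhurko and S.~Sun. The
inducibility of 6-vertex graphs. arXiv:2606.00290, 2026.
\bibitem{Bouwer} I.~Z. Bouwer. Section graphs for finite permutation groups.
\emph{J. Combin. Theory}, 6:378--386, 1969.
\bibitem{BS} J.~I. Brown and A.~Sidorenko. The inducibility of complete bipartite graphs.
\emph{J. Graph Theory}, 18:629--645, 1994.
\bibitem{CL} W.~Chen and X.~Liu. Exact extremal constructions for the inducibility of
blowup graphs. arXiv:2606.06202, 2026.
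\bibitem{EL} C.~Even-Zohar and N.~Linial. A note on the inducibility of 4-vertex graphs.
\emph{Graphs Combin.}, 31:1367--1380, 2015.
\bibitem{FHL} J.~Fox, H.~Huang and C.~Lee. A solution to the inducibility problem for
almost all graphs. Manuscript.
\bibitem{FR} P.~Frankl and V.~R\"odl. Hypergraphs do not jump. \emph{Combinatorica},
4:149--159, 1984.
\bibitem{HHN} H.~Hatami, J.~Hirst and S.~Norine. The inducibility of blow-up graphs.
\emph{J. Combin. Theory Ser. B}, 109:196--212, 2014.
\bibitem{HN} H.~Hatami and S.~Norine. Undecidability of linear inequalities in graph
homomorphism densities. \emph{J. Amer. Math. Soc.}, 24:547--565, 2011.
\bibitem{Hirst} J.~Hirst. The inducibility of graphs on four vertices.
\emph{J. Graph Theory}, 75:231--243, 2014.
\bibitem{HO} I.~Hodkinson and M.~Otto. Finite conformal hypergraph covers and Gaifman
cliques in finite structures. \emph{Bull. Symbolic Logic}, 9:387--405, 2003.
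\bibitem{LLL} Li, Liu and Liu. Preprint, 2026, as cited in Section~1 of~\cite{LL}.
\bibitem{LL} H.~Li and X.~Liu. Turing universality, computability, and incompleteness in
hypergraph Tur\'an theory. arXiv:2609.04295, 2026.
\bibitem{LMZ} X.~Liu, J.~Ma and T.~Zhu. The inducibility of Tur\'an graphs.
arXiv:2601.10548, 2026.
\bibitem{LMR} X.~Liu, D.~Mubayi and C.~Reiher. The feasible region of induced graphs.
\emph{J. Combin. Theory Ser. B}, 158:105--135, 2023.
\bibitem{LP} X.~Liu and O.~Pikhurko. Hypergraph Tur\'an densities can have arbitrarily
large algebraic degree. \emph{J. Combin. Theory Ser. B}, 161:407--416, 2023.
\bibitem{Mat} Y.~Matiyasevich. \emph{Hilbert's Tenth Problem}. MIT Press, 1993.
\bibitem{PG} N.~Pippenger and M.~C. Golumbic. The inducibility of graphs.
\emph{J. Combin. Theory Ser. B}, 19:189--203, 1975.
\bibitem{XY} Y.~Xiao and H.~Yang. Prescribed number fields in single degree Tur\'an
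spectra. arXiv:2611.41011, 2026.
\bibitem{Yuster} R.~Yuster. On the exact maximum induced density of almost all graphs and
their inducibility. \emph{J. Combin. Theory Ser. B}, 136:81--109, 2019.
\end{thebibliography}

\end{document}
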